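\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{propx}[thmx]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Complete surfaces of constant affine mean curvature]{Regular domains and complete surfaces\\ of constant affine mean curvature}
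\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete convex surfaces in affine $3$-space with constant affine mean curvature of hyperbolic type. For each value of the curvature, they are in bijection with the regular domains that contain no line. This extends the Cheng--Yau classification of hyperbolic affine spheres by convex cones, and shows that Euclidean and affine completeness are equivalent for these surfaces. Uniqueness follows from a two-point maximum principle for the underlying fourth-order equation. Using the recent affine Bernstein theorem in higher dimensions, we also prove existence for hypersurfaces of dimension at most nine, and obtain invariant ones for all affine deformations of divisible convex cones in these dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A locally strongly convex surface in the affine space $\A^3$ has an \emph{affine mean curvature} $H$, invariant under volume-preserving affine maps. We choose its sign so that hyperboloids have $H>0$, which is the opposite of the classical convention. Surfaces with Constant Affine Mean Curvature (CAMC) are the critical points of affine area under a volume constraint, and they solve a nonlinear equation of order four.

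Classifying the complete ones is a basic problem of affine differential geometry (see \cite{LSZH,Simon}). We call a surface \emph{complete} if it is the entire boundary of a convex set, and \emph{affine complete} if its Blaschke metric is complete. The second property implies the first \cite{TW02}. The problem splits into three cases:
\begin{itemize}
\item If $H<0$, a complete surface is an ellipsoid \cite{LJ03}.
\item If $H=0$, it is an elliptic paraboloid. This is the affine Bernstein theorem of Trudinger and Wang \cite{TW00}, conjectured by Chern.
\item If $H>0$, there are many examples. Cheng and Yau \cite{CY} found a hyperbolic affine sphere in every proper convex cone, and Wang and Li \cite{WL} constructed solutions with smooth data at infinity. To our knowledge, neither a classification nor a general existence or uniqueness theorem was available.
\end{itemize}
In this paper we settle the third case. The answer is given by the regular domains that Nie and Seppi \cite{NS22,NS23} used to extend the work of Mess \cite{Mess} to affine deformations of convex cones.

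\subsection*{Regular domains and CAMC surfaces}
A convex set $K$ is \emph{proper} if it contains no line. Its \emph{recession cone} consists of the vectors $V$ with $\overline K+V\subset\overline K$. A closed half-space containing $K$ is called \emph{null} if its boundary is parallel to a nonzero vector of this cone. The interior of the intersection of all null half-spaces is the domain \emph{generated} by $K$, or by $\pa K$. A convex domain is \emph{regular} if it generates itself.

A proper regular domain whose recession cone has nonempty interior $C$ is $C$-regular in the sense of \cite{NS22,NS23}, and every proper $C$-regular domain is regular. Our definition also allows recession cones with empty interior, which are needed for the classification.

\begin{thmx}\label{thmA}
Fix $H>0$.
\begin{enumerate}
\item Every complete surface in $\A^3$ with CAMC $H$ generates a proper regular domain and is asymptotic to its boundary.
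\item Every proper regular domain $D\subset\A^3$ is generated by exactly one complete surface with CAMC $H$.
\item This surface is affine complete, is contained in $D$, and depends continuously on $D$.
\end{enumerate}
\end{thmx}
Here ``asymptotic'' means that the Euclidean distance to $\pa D$ tends to zero at infinity on the surface. Continuity refers to local Hausdorff convergence of domains and smooth convergence of surfaces on compact sets.

If $D$ is a cone, the surface is the Cheng--Yau affine sphere. If $D=\{y_1>0,\ y_2>y_3^2\}$, whose recession cone is planar, uniqueness and symmetry force it to be a level set of $y_1^2(y_2-y_3^2)^3$. Theorem \ref{thmA} is the affine counterpart of the classification of entire constant mean curvature hypersurfaces in Minkowski space by Bonsante, Seppi and Smillie \cite{BSS}, where the equation has order two.

\subsection*{Affine deformations and higher dimensions}
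Nie and Seppi construct surfaces of constant affine \emph{Gaussian} curvature in a $C$-regular domain when $C$ satisfies a circle condition \cite{NS22}, or when the domain is preserved by an affine deformation $\Gamma_\tau=\{(A,\tau(A))\mid A\in\Gamma\}$ of a group $\Gamma$ quasi-dividing $C$ \cite{NS23}. Theorem \ref{thmA} requires neither hypothesis. In the setting of \cite{NS23}, a cocycle $\tau$ is \emph{admissible} if $\tau(A)$ lies in the image of $A-I$ for every parabolic $A\in\Gamma$, and we get:

\begin{corx}\label{corB}
Let $C\subset\R^3$ be a proper convex cone, quasi-divisible by a torsion-free group $\Gamma<\SL(3,\R)$ whose quotient surface has $m\geq0$ punctures. Let $\tau\in Z^1(\Gamma,\R^3)$ and $H>0$. Then $\Gamma_\tau$ preserves a complete surface with CAMC $H$ and recession cone $\overline C$ if and only if $\tau$ is admissible. In this case, these surfaces correspond bijectively to the invariant $C$-regular domains, hence are parametrized by $\R_{\geq0}^m$.
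\end{corx}

As explained in \cite{NS23}, the theory for Gaussian curvature does not extend to higher dimensions, because of the singular solutions of Bonsante and Fillastre \cite{BF} (see also \cite{Ablondi}). For affine mean curvature, smooth solutions persist.

\begin{thmx}\label{thmC}
Let $3\leq n\leq 9$ and $H>0$.
\begin{enumerate}
\item A domain $D\subset\A^{n+1}$ is generated by a complete hypersurface with CAMC $H$ if and only if it is proper and regular. The hypersurface can then be chosen affine complete and contained in $D$.
\item Let $\Gamma<\SL(n+1,\R)$ be a torsion-free group dividing a proper convex cone $C$. Then every affine deformation $\Gamma_\tau$ acts cocompactly on an affine complete hypersurface with CAMC $H$, which generates an invariant $C$-regular domain and is contained in it.
\end{enumerate}
\end{thmx}
Theorem \ref{thmC} relies on the affine Bernstein theorem in dimensions $3$ to $9$, from the recent preprint \cite{OAI}. This is the only source of the bound on $n$. Theorem \ref{thmA} and Corollary \ref{corB} do not use that preprint.

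\subsection*{A two-point maximum principle}
The main obstacle to uniqueness is that the usual comparison principle fails for a fourth-order equation. We replace it with a statement about pairs of points. For a hypersurface $X:\Sigma\to\A^{n+1}$ with affine conormal $\nu$, consider the affine functions
\begin{equation}\label{eq_ell}
\ell_p(Y):=1+\pair{\nu(p)}{Y-X(p)},\qquad p\in\Sigma,\ Y\in\A^{n+1}.
\end{equation}
The data of a second hypersurface will be marked with primes.

\begin{propx}\label{propD}
Let $\Sigma,\Sigma'$ be surfaces in $\A^3$ with $H=1$, not necessarily complete. If
$$
\big(3+\ell_p(X'(q))\big)\big(3+\ell'_q(X(p))\big)
$$
has a local minimum at a point of $\Sigma\times\Sigma'$ where both factors are positive, then its value there is at least $16$.
\end{propx}
The constant is attained on the diagonal when $\Sigma=\Sigma'$. The proposition is a nonlinear relative of Miranda's observation \cite{Miranda} that $|\nabla\phi|^2-\phi\Delta\phi$ is subharmonic for every biharmonic function $\phi$ of two variables. The idea of extremizing a pairing between two surfaces is borrowed from the study of maximal surfaces in pseudo-hyperbolic spaces \cite{CTT}.

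\begin{remark*}
We do not prove uniqueness for $n\geq3$. We also do not know whether the surfaces of Theorem \ref{thmA} foliate $D$ as $H$ varies.
\end{remark*}

\subsection*{Organization of the paper}
In \S\ref{sec_domains} we identify the domain generated by a complete CAMC hypersurface. In \S\ref{sec_smooth} we solve the problem for smooth data at infinity, and in \S\ref{sec_estimates} we prove the estimates needed to pass to arbitrary regular domains. Proposition \ref{propD} and uniqueness are proved in \S\ref{sec_twopoint}. The main results are deduced in \S\ref{sec_proofs}.

\section{Regular domains and CAMC hypersurfaces}\label{sec_domains}
In this section and the next one, $n\geq2$ is arbitrary. Hypersurfaces are smooth, connected, locally strongly convex and without boundary. We fix an auxiliary Euclidean structure on $\A^{n+1}$ compatible with the volume form.

\subsection{Affine differential geometry}
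We refer to \cite{LSZH} for the following facts. A hypersurface $X:\Sigma\to\A^{n+1}$ has a Blaschke metric $h$, an affine normal $N$ pointing to its convex side, and a conormal $\nu$. The shape operator is defined by $dN=dX\circ S$, and $H=\frac1n\tr S$. With $\Delta$ the Laplacian of $h$, we have
\begin{gather}
\pair{\nu}{dX}=0,\qquad \pair{\nu}{N}=1,\qquad \pair{d\nu}{N}=0,\qquad \pair{d\nu}{dX}=-h,\label{eq_dual}\\
\Delta X=nN,\qquad \Delta\nu=nH\nu,\qquad |\nu|=\kappa^{-\frac1{n+2}},\label{eq_laplace}
\end{gather}
where $\kappa$ is the Euclidean Gauss--Kronecker curvature. If $e_1,\dots,e_n$ is an $h$-orthonormal tangent basis, then $(e_1,\dots,e_n,N)$ has determinant $\pm1$. By \eqref{eq_dual}, its dual basis is $(-d\nu(e_1),\dots,-d\nu(e_n),\nu)$.

An affine map of determinant $\lambda^{n+2}$, with $\lambda>0$, multiplies $h$ by $\lambda^2$ and divides $H$ by $\lambda^2$. So it is enough to prove our results for $H=1$. In that case, the functions \eqref{eq_ell} satisfy, for every fixed $Y$,
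\begin{equation}\label{eq_eigen}
\Delta_p\,\ell_p(Y)=n\pair{\nu}{Y-X}+2n-n=n\,\ell_p(Y).
\end{equation}

We call $\Sigma$ \emph{complete} if it is embedded as the boundary of a closed convex set $K$. This is equivalent to completeness of the induced Euclidean metric \cite{vH}. Trudinger and Wang \cite{TW02} proved that \emph{every affine complete hypersurface of dimension $n\geq2$ is complete}.

If $\Sigma$ is complete, then $K=\bigcap_p\{\ell_p\geq1\}$ is strictly convex and the Gauss map is injective. If moreover $\Sigma$ is noncompact, the recession cone $R$ of $K$ is nonzero and proper. The positive multiples of the conormals are then exactly the covectors that are positive on $R\setminus\{0\}$.

\subsection{The domain generated by a CAMC hypersurface}
For a complete hypersurface $\Sigma=\pa K$ with $H=1$, let $D_\Sigma$ be the convex domain whose closure is
$$
\overline{D}_\Sigma=\bigcap_{p\in\Sigma}\{\ell_p\geq0\}.
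$$
This set contains $K$ and has the same recession cone $R=\{V\mid \pair{\nu}{V}\geq0\text{ on }\Sigma\}$.

\begin{proposition}\label{prop_domain}
$D_\Sigma$ is a proper regular domain and is generated by $\Sigma$. If $n=2$, then $\Sigma$ is asymptotic to $\pa D_\Sigma$.
\end{proposition}
\begin{proof}
Write $D=D_\Sigma$ and fix $Y_0$ in the interior of $K$. Since $\Delta\nu=n\nu$ and $\nu\neq0$, the hypersurface is noncompact. Since $R$ is proper, so is $D$.

\emph{Step 1: $D$ is regular.} Let $Y\notin\overline D$, so that $\ell_{p_0}(Y)<0$ for some $p_0$. Put $F(p)=\ell_p(Y_0)\geq1$. By \eqref{eq_eigen}, the quotient $Q(p)=\ell_p(Y)/F(p)$ solves
$$
\Delta Q+2h(\nabla\log F,\nabla Q)=0.
$$
The minimum principle on an exhaustion of $\Sigma$ gives a divergent sequence $(p_j)$ with $Q(p_j)\leq Q(p_0)<0$.

The affine functions $\theta_j=\ell_{p_j}/F(p_j)$ are nonnegative on $D$ and equal $1$ at $Y_0$. So a subsequence converges to an affine function $\theta$ with $\theta\geq0$ on $D$ and $\theta(Y)<0$. We may assume that the directions from $Y_0$ to $X(p_j)$ converge to a unit vector $V\in R$. As $0<\theta_j(X(p_j))\leq1$ and $X(p_j)\to\infty$, we get $d\theta(V)=0$. Hence $\{\theta\geq0\}$ is a null half-space of $D$ that misses $Y$.

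\emph{Step 2: an area bound.} For $\delta>0$, let $E_\delta$ be the set of $p\in\Sigma$ such that the Euclidean ball $B(X(p),\delta)$ lies in $D$. The function $\ell_p$ is positive on this ball and equals $1$ at its center, so $|\nu(p)|\leq1/\delta$. Thus $\kappa\geq\delta^{n+2}$ on $E_\delta$. Since the Gauss map is injective, $E_\delta$ has finite Euclidean area.

\emph{Step 3: $\Sigma$ generates $D$.} By Step 1, it suffices to show that every null half-space $\{\theta\geq0\}$ of $K$ contains $D$. Take $V\in R\setminus\{0\}$ with $d\theta(V)=0$, and suppose that $\theta(Y)<0$ for some $Y\in D$. Choose $\delta$ with $B(Y,2\delta)\subset D\cap\{\theta<0\}$ and $B(Y_0,2\delta)\subset K$. The vector $e=Y_0-Y$ is not parallel to $V$, because $d\theta(e)>0$.

For every $Z$ in the half-cylinder $B(Y,\delta)+\R_{\geq0}V$, we have $Z\notin K$ and $Z+e\in K$. The segment $[Z,Z+e]$ therefore meets $\Sigma$, and does so in $E_\delta$. So the projection of $E_\delta$ along $e$ has infinite area, contradicting Step 2.

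\emph{Step 4: asymptotics for $n=2$.} The cone $R$ is not a ray, since otherwise the regular domain $D$ would contain a line. So $R$ contains a planar sector $T$. Given $p\in\Sigma$, choose a unit normal to $T$ making an angle at most $\pi/2$ with the outer unit normal of $K$ at $p$, and let $e$ be the unit vector bisecting them.

If $V\in T$ and $|V|<\delta/3$, the ray in the direction $e$ from $X(p)+V\in K$ crosses the tangent plane at $p$ within length $\sqrt2|V|$. It thus meets $\Sigma$ inside $B(X(p),\delta)$. Projecting along $e$, we see that the area of $\Sigma\cap B(X(p),\delta)$ has a positive lower bound independent of $p$. For $p\in E_{2\delta}$, this piece lies in $E_\delta$. By Step 2, $E_{2\delta}$ is bounded for every $\delta$, as required.
\end{proof}

\subsection{Support functions}\label{subsec_support}
We use unimodular coordinates $(y,\eta)\in\R^n\times\R$. A smooth function $u$ with $\D^2u>0$ on a convex domain $\Omega\subset\R^n$ defines a hypersurface $\Sigma_u$ by $X(z)=(\D u,\ z\cdot\D u-u)$. Put $w=(\det\D^2u)^{-1/(n+2)}$ and $L=u^{ij}\pa_{ij}$, where $(u^{ij})=(\D^2u)^{-1}$. Then
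$$
\nu=\frac{(-z,1)}{w},\qquad h=\frac{\D^2u}{w},\qquad N=(-\D w,\ w-z\cdot\D w),\qquad nH=-Lw.
$$
With $v=u+w$, the equation $H=1$ becomes the system
\begin{equation}\label{eq_system}
\det\D^2u=(v-u)^{-n-2},\qquad u^{ij}v_{ij}=0,\qquad v>u.
\end{equation}

For $\Omega$ bounded and $\varphi\in C^0(\pa\Omega)$, define the proper regular domain
$$
D(\Omega,\varphi):=\{(y,\eta)\mid \eta>z\cdot y-\varphi(z)\ \text{ for all }z\in\pa\Omega\}.
$$
Suppose that $u\in C^0(\overline\Omega)$ and that $\Sigma_u$ is complete. The half-spaces containing $\Sigma_u$ are the sets $\{\eta\geq z\cdot y-c\}$ with $z\in\overline\Omega$ and $c\geq u(z)$, and the null ones are those with $z\in\pa\Omega$. Hence $\Sigma_u$ generates $D(\Omega,u|_{\pa\Omega})$, as in the dictionary of \cite[\S3]{NS23}.

We say that $D(\Omega,\varphi)$ has \emph{smooth data} if $\Omega$ is smooth and uniformly convex and $\varphi$ is smooth. For convex domains, $D_j\to D$ means that each compact subset of $D$ eventually lies in $D_j$, and each compact set disjoint from $\overline D$ is eventually disjoint from $D_j$. This is local Hausdorff convergence of the closures, and it is metrizable.

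\begin{lemma}\label{lem_approx}
Every proper regular domain $D$ is, in suitable coordinates, a limit of domains with smooth data.
\end{lemma}
\begin{proof}
Choose coordinates in which $(0,1)$ belongs to the recession cone $R$. The interior of the dual cone $R^*$ is then $\{t(-z,1)\mid t>0,\ z\in\Omega_\infty\}$ for a convex domain $\Omega_\infty$, possibly unbounded. Exhaust $\Omega_\infty$ by bounded, smooth, uniformly convex domains $\Omega_j$. Every point of $\pa R^*$ is a limit of covectors $t_j(-z_j,1)$ with $t_j>0$ and $z_j\in\pa\Omega_j$.

Now $\overline D$ is a countable intersection of null half-spaces, so it is a limit of finite intersections. Their conormals lie in $\pa R^*$. Perturbing them as above, we see that $D$ is a limit of domains
$$
P=\{\eta>z_i\cdot y-c_i,\ i=1,\dots,k\},
$$
where the $z_i$ are distinct points on the boundary of one $\Omega_j$. Take $\varphi,\chi\in C^\infty(\pa\Omega_j)$ such that $\varphi(z_i)=c_i$, and $\chi\geq0$ vanishes exactly at the $z_i$. By compactness of $\pa\Omega_j$, the domains $D(\Omega_j,\varphi+t\chi)$ increase to $P$ as $t\to\infty$. A diagonal argument concludes.
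\end{proof}

\section{Domains with smooth data}\label{sec_smooth}
In this section we prove the following statement.

\begin{proposition}\label{prop_smooth}
Every domain $D(\Omega,\varphi)$ with smooth data is generated by an affine complete hypersurface with $H=1$.
\end{proposition}
The existence of complete solutions for smooth data is due to Wang and Li \cite{WL}. We give a proof because we need affine completeness. The fixed point scheme is modeled on the treatment of the second boundary value problem in \cite{TW05}.

\subsection{Interior regularity}
Besides the solvability, comparison principle and stability for Alexandrov solutions of the Monge--Amp\`ere equation (see \cite{Figalli}), we use the following results. They concern convex functions whose Monge--Amp\`ere densities lie locally between positive constants.
\begin{itemize}
\item[(R1)] The set where such a function agrees with a supporting affine function is a single point or has no extreme point in the open domain. If the density bounds are global, the domain is smooth and uniformly convex, and the boundary values are smooth, then the function is strictly convex \cite{Caf1}.
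\item[(R2)] Consider a locally bounded family of such functions $u$, with uniform density bounds, whose closure under locally uniform convergence consists of strictly convex functions. If the densities are locally bounded in $C^\gamma$, $0<\gamma<1$, the family is locally bounded in $C^{2,\gamma}$ \cite{Caf2}.
\item[(R3)] For the $C^2$ members $u$ of a family as in the first sentence of (R2), uniformly bounded solutions of $u^{ij}v_{ij}=0$ are locally bounded in $C^\gamma$. The exponent depends only on $n$ and the density bounds \cite{CG}.
\end{itemize}

\begin{lemma}\label{lem_interior}
Let $(u_j,v_j)$ be smooth solutions of \eqref{eq_system} on convex domains converging to a proper convex domain $\Omega$. Assume that $u_j$, $v_j$ and $1/(v_j-u_j)$ are locally uniformly bounded. Assume also that $u_j\to u$, where $u\in C^0(\overline\Omega)$ has derivative $-\infty$ at each boundary point along segments entering $\Omega$. Then a subsequence of $(u_j,v_j)$ converges smoothly on compact sets to a solution of \eqref{eq_system}.
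\end{lemma}
\begin{proof}
The subset of $\overline\Omega$ where $u$ agrees with a supporting affine function is closed, convex and proper, so it has an extreme point. It misses $\pa\Omega$ by the hypothesis on derivatives. By (R1) it is a point, so $u$ is strictly convex. Now (R3) bounds $v_j$ locally in a H\"older norm, (R2) bounds the second derivatives of $u_j$ in such a norm, and Schauder estimates bound all higher derivatives.
\end{proof}

\subsection{Proof of Proposition \ref{prop_smooth}}
Choose $\rho\in C^\infty(\overline\Omega)$ vanishing on $\pa\Omega$, with $\D^2\rho<0$ on $\overline\Omega$. Extend $\varphi$ smoothly to $\overline\Omega$, and fix $M>0$ such that $\varphi^-=\varphi-M\rho$ is convex and $\varphi^+=\varphi+M\rho$ is concave.

\emph{Step 1: solving \eqref{eq_system} with $u=\varphi$ and $v=\varphi+\eps$ on $\pa\Omega$, for $\eps>0$.} Choose $M_\eps>0$ with $\det(-M_\eps\D^2\rho)\geq\eps^{-n-2}$. Let $w\in C^0(\overline\Omega)$ be locally H\"older in $\Omega$ and satisfy
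\begin{equation}\label{eq_class}
\eps\leq w\leq\eps+(2M+M_\eps)\rho.
\end{equation}
Let $u$ be the Alexandrov solution of $\det\D^2u=w^{-n-2}$ with boundary value $\varphi$. By comparison, $\varphi^--M_\eps\rho\leq u\leq\varphi^+$. By (R1), all these functions $u$ and their limits are strictly convex. By (R2), $L=u^{ij}\pa_{ij}$ is locally uniformly elliptic with locally H\"older coefficients.

Since $\varphi^\pm+\eps$ are barriers, there is a unique solution of $Lv=0$ with boundary value $\varphi+\eps$, and
\begin{equation}\label{eq_v}
\varphi^-+\eps\leq v\leq\varphi^++\eps.
\end{equation}
Put $Tw=v-u$. As $L(Tw)=-n$, the minimum principle gives $Tw\geq\eps$, so $Tw$ satisfies \eqref{eq_class}. Fix a compact exhaustion $(E_k)$ of $\Omega$. By (R3), there are $\gamma$ and $M_k$, independent of $w$, with $\|Tw\|_{C^\gamma(E_k)}\leq M_k$.

The functions satisfying \eqref{eq_class} and these H\"older bounds form a nonempty compact convex subset of $C^0(\overline\Omega)$, which $T$ maps into itself. On it, $T$ is continuous, by the interior estimates and uniqueness for the two Dirichlet problems. Schauder's fixed point theorem gives a solution $(u_\eps,v_\eps)$, which is smooth in $\Omega$ by bootstrapping.

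\emph{Step 2: letting $\eps\to0$.} From
$$
-\D^2\sqrt\rho=\frac{-\D^2\rho}{2\sqrt\rho}+\frac{\D\rho\otimes\D\rho}{4\rho^{3/2}}
$$
and $\D\rho\neq0$ on $\pa\Omega$, we see that $\det(-\D^2\sqrt\rho)$ is comparable to $(\sqrt\rho)^{-n-2}$. So there are constants $0<c_1<c_2$ such that the functions $\omega_i=c_i\sqrt\rho$ satisfy
$$
\det(-\D^2\omega_1)\leq\omega_1^{-n-2},\qquad \det(-\D^2\omega_2)\geq\omega_2^{-n-2}.
$$
We claim that
\begin{equation}\label{eq_barrier}
\varphi^--\omega_2\leq u_\eps\leq\varphi^++\eps-\omega_1.
\end{equation}
Write $w_\eps=v_\eps-u_\eps$. If the upper bound fails, the difference has a positive interior maximum. There $\D^2u_\eps\leq-\D^2\omega_1$, hence $w_\eps\geq\omega_1$, whereas \eqref{eq_v} gives $w_\eps<\omega_1$. If the lower bound fails, we similarly find a point where $\D^2u_\eps\geq-\D^2\omega_2$, hence $w_\eps\leq\omega_2$, whereas \eqref{eq_v} gives $w_\eps>\omega_2$. This proves the claim.

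It follows that $\omega_1-2M\rho\leq w_\eps\leq\omega_2+2M\rho+\eps$. We use the lower bound near $\pa\Omega$, and the minimum principle for $Lw_\eps=-n$ away from it, to obtain
\begin{equation}\label{eq_w}
c_3\sqrt\rho\leq w_\eps\leq c_4\sqrt\rho+\eps
\end{equation}
with positive constants independent of $\eps$. By Lemma \ref{lem_interior}, a subsequence converges to a smooth solution $(u,v)$ of \eqref{eq_system}. It satisfies \eqref{eq_barrier} and \eqref{eq_w} with $\eps=0$. In particular, $u\in C^0(\overline\Omega)$ and $u|_{\pa\Omega}=\varphi$.

\emph{Step 3: affine completeness.} It suffices to bound $|d\log\rho|_h$, since $\log\rho\to-\infty$ at $\pa\Omega$. Let $z_j\to z_\infty\in\pa\Omega$ and $\delta_j=\rho(z_j)$. Take orthonormal axes, the last one along $\D\rho(z_j)$, and write
$$
z=z_j+(\sqrt{\delta_j}\,\zeta',\ \delta_j\zeta_n).
$$
Along a subsequence, $\rho/\delta_j$ converges smoothly to $\rho_\infty=1+|\D\rho(z_\infty)|\zeta_n-q(\zeta')$, where $q$ is a positive definite quadratic form. The rescaled domains converge to the proper domain $\{\rho_\infty>0\}$.

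Let $a_j$ be the first-order Taylor polynomial of $\varphi$ at $z_j$. The functions
$$
\tilde u_j=(u-a_j)/\sqrt{\delta_j},\qquad \tilde v_j=(v-a_j)/\sqrt{\delta_j}
$$
solve \eqref{eq_system} in the variable $\zeta$ and define the same metric $h$. On bounded sets of $\zeta$, we have $\varphi^\pm-a_j=O(\delta_j)$. So by \eqref{eq_barrier}, a subsequence of $\tilde u_j$ converges to a function between $-c_2\sqrt{\rho_\infty}$ and $-c_1\sqrt{\rho_\infty}$. By \eqref{eq_w}, Lemma \ref{lem_interior} applies.

Hence, along a subsequence, $h(z_j)$ converges in the coordinates $\zeta$ to a positive definite form, while $d\log\rho(z_j)$ also converges. As $(z_j)$ was arbitrary, $|d\log\rho|_h$ is bounded. So $\Sigma_u$ is affine complete, and it generates $D(\Omega,\varphi)$ by \S\ref{subsec_support}.\qed

\section{Uniform estimates and compactness}\label{sec_estimates}
In this section we assume $2\leq n\leq9$, in order to use the affine Bernstein theorem.

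\begin{theorem}[{\cite{TW00,TW02,LJ01} for $n=2$, \cite{OAI} for $3\leq n\leq9$}]\label{thm_bernstein}
An affine complete hypersurface in $\A^{n+1}$ with $H=0$ is an elliptic paraboloid.
\end{theorem}

\subsection{Graphs of uniform size}
\emph{Adapted coordinates} at $p\in\Sigma$ are the affine coordinates $(y,\eta)$ with origin $X(p)$ and basis $(e_1,\dots,e_n,N(p))$, where $(e_i)$ is $h$-orthonormal. They are unimodular, and in them $\ell_p=1+\eta$. Near $p$, the hypersurface is the graph of a function $f$ with $f(0)=0$, $\D f(0)=0$ and $\D^2f(0)=I$.

Let $r(p)$ be the supremum of the radii $r$ such that a neighborhood of $p$ is such a graph over $\{|y|<r\}$, with $\frac12I\leq\D^2f\leq2I$. The function $r$ is locally bounded away from zero. An affine map of determinant $\lambda^{n+2}$ changes adapted coordinates by $(y,\eta)\mapsto(\lambda y,\lambda^2\eta)$, so it multiplies $r$ by $\lambda$.

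\begin{lemma}\label{lem_compact}
Let $(\Sigma_j,p_j)$ be pointed affine complete hypersurfaces with CAMC $H_j\in[0,1]$. Assume that the adapted coordinate maps at $p_j$ are bounded, and that $r$ has a uniform positive lower bound on $h$-balls about $p_j$ whose radii tend to infinity. Then a subsequence converges smoothly, as pointed immersions, to an affine complete hypersurface with CAMC $\lim H_j$.
\end{lemma}
\begin{proof}
On a graph we have $\nu=\sigma(-\D f,1)$ and $h=\sigma\D^2f$, where $\sigma=(\det\D^2f)^{-1/(n+2)}$. The last component of $\Delta\nu=nH\nu$ reads
$$
f^{ij}(\sigma^{n+1})_{ij}=n(n+1)H\sigma^{n+2}.
$$
Where $\frac12I\leq\D^2f\leq2I$, the Krylov--Safonov estimate bounds $\sigma$ locally in a H\"older norm. Then (R2) and Schauder estimates bound all derivatives of $f$ on a smaller ball.

In these charts, $h$ is uniformly positive with bounded derivatives, and the change between adapted coordinates at nearby points is bounded. The Cheeger--Gromov and Arzel\`a--Ascoli theorems give a limit immersion. Its Blaschke metric is the limit metric, which is complete.
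\end{proof}

\begin{proposition}\label{prop_radius}
There is $r_0=r_0(n)\in(0,1]$ such that $r>r_0$ on every affine complete hypersurface with $H=1$.
\end{proposition}
\begin{proof}
Otherwise there are such hypersurfaces $\Sigma_j$ and points $p_j$ with $r(p_j)\to0$. We may assume that $r\geq r(p_j)/2$ on the ball of radius $j\,r(p_j)$ about $p_j$. Indeed, if this fails, replace $p_j$ by a point of that ball where $r<r(p_j)/2$, and repeat. The process stops, since otherwise it yields a Cauchy sequence in $\Sigma_j$ along which $r\to0$.

Rescale so that $r(p_j)=1$, and pass to adapted coordinates at $p_j$. The affine mean curvatures now tend to $0$. By Lemma \ref{lem_compact} and Theorem \ref{thm_bernstein}, a subsequence converges smoothly to a paraboloid, which in adapted coordinates is $\eta=|y|^2/2$. So $r(p_j)\geq2$ for large $j$, a contradiction.
\end{proof}

\subsection{Position of the generated domain}
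\begin{corollary}\label{cor_position}
There is $c=c(n)>0$ such that every affine complete hypersurface $\Sigma=\pa K$ with $H=1$ has the following properties.
\begin{enumerate}
\item In adapted coordinates at any point,
$$
B(0,c)\subset D_\Sigma\subset\{\eta>c|y|-c^{-1}\}.
$$
In particular, $K\subset D_\Sigma$.
\item If $B(Y_0,\delta)\subset D_\Sigma$ and $\ell_p(Y_0)\leq M$, then the adapted coordinate maps at $p$ lie in a compact set of affine automorphisms depending only on $n,Y_0,\delta,M$. In particular, $p\mapsto\ell_p(Y_0)$ tends to $+\infty$ at infinity on $\Sigma$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Let $U\subset\Sigma$ be the graph of $f$ over $\{|y|\leq r_0\}$. For $q\in U$ lying over $y_q$,
$$
\ell_q(y,\eta)=1+\sigma(y_q)\big(\eta-f(y_q)-\D f(y_q)\cdot(y-y_q)\big),\qquad \tfrac12\leq\sigma\leq2.
$$
These functions have uniformly bounded coefficients. Since $\D^2f\geq\frac12I$, the slopes $\D f(y_q)$ cover the ball of radius $r_0/2$. This gives the second inclusion. Since $\ell_q(0)\geq1$, it also shows that $\ell_q>0$ on a uniform ball about $0$ for all $q\in U$.

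Now let $q\notin U$, and let $\xi$ be the inner unit normal at $q$ in these coordinates. By injectivity of the Gauss map, $1-\xi_{n+1}$ has a uniform positive lower bound. The set $K$ contains $\{|y|^2\leq\eta\leq r_0^2/4\}$, hence the ball of radius $r_1=r_0^2/8$ centered at $(0,r_1)$. The tangent hyperplane at $q$ is therefore at distance at least $r_1(1-\xi_{n+1})$ from $0$. So $\ell_q\geq1$ on a uniform ball about $0$, and the first inclusion follows.

(2) By symmetry about $Y_0$, we have $0<\ell_p<2M$ on $B(Y_0,\delta)$. By (1), the adapted coordinates map this ball into a fixed bounded set. The coordinate maps are thus bounded, and so are their inverses, because their determinants are $\pm1$. In particular $X(p)$ is bounded, and the last assertion follows since $\Sigma$ is properly embedded.
\end{proof}

\begin{proposition}\label{prop_limit}
Let $\Sigma_j=\pa K_j$ be affine complete hypersurfaces with $H=1$. If $D_{\Sigma_j}$ converges to a proper regular domain $D$, then a subsequence of $\Sigma_j$ converges smoothly to an affine complete hypersurface $\Sigma$ with $H=1$ and $D_\Sigma=D$.
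\end{proposition}
\begin{proof}
We first show that some $Y_0\in D$ lies outside infinitely many $K_j$. If not, any given $Y\in\pa D$ is a limit of points $Y_j\in\Sigma_j$. By Corollary \ref{cor_position} (1), each $Y_j$ is the center of an ellipsoid of fixed volume in $D_{\Sigma_j}$. These ellipsoids are uniformly bounded, since otherwise $\overline D$ would contain a line through $Y$. A subsequence converges to a solid ellipsoid in $\overline D$ centered at $Y\in\pa D$, which is impossible.

So along a subsequence there are points $p_j\in\Sigma_j$ with $\ell_{p_j}(Y_0)<1$. A fixed ball about $Y_0$ lies in $D_{\Sigma_j}$ for large $j$. By Corollary \ref{cor_position} (2), Proposition \ref{prop_radius} and Lemma \ref{lem_compact}, a further subsequence converges to an affine complete hypersurface $\Sigma=\pa K$ with $H=1$.

Passing to the limit in $\Sigma_j\subset D_{\Sigma_j}$ and in the inequalities $\ell_p\geq0$ on $D_{\Sigma_j}$, we obtain $K\subset\overline D\subset\overline D_\Sigma$. The three sets therefore have the same recession cone. So every null half-space of $D$ is a null half-space of $K$, and contains $D_\Sigma$ by Proposition \ref{prop_domain}. As $D$ is regular, $D_\Sigma=D$.
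\end{proof}

\section{The two-point maximum principle}\label{sec_twopoint}
In this section $n=2$.

\subsection{The local inequality}
Let $\Sigma,\Sigma'$ be surfaces with $H=1$, and let $G$ be a function on $\Sigma$ with $\Delta G=2G$. On the Riemannian product $\Sigma\times\Sigma'$, put
$$
A=\ell_p(X'(q))+G(p),\qquad A'=\ell'_q(X(p)),\qquad \mu=\pair{\nu'(q)}{N(p)},\qquad \mu'=\pair{\nu(p)}{N'(q)}.
$$

\begin{lemma}\label{lem_twopoint}
Suppose that $a\Hess A+b\Hess A'\geq0$ at $(p,q)$, for some $a,b\in\R$. Then at this point, $U=aA+b\mu$ and $U'=bA'+a\mu'$ are nonnegative, and
$$
UU'\geq(a\mu+b)(a+b\mu').
$$
\end{lemma}
\begin{proof}
Choose orthonormal tangent bases $e_1,e_2$ at $p$ and $e_1',e_2'$ at $q$ such that, with $e_3=N(p)$ and $e_3'=N'(q)$, both frames have determinant $1$. Write $e_j'=\sum_ig_{ij}e_i$, where $g\in\SL(3,\R)$, and put $\bar g=g^{-1}$. Then $g_{33}=\mu'$ and $\bar g_{33}=\mu$.

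Consider the $2\times2$ matrices $P=(g_{ij})_{i,j\leq2}$ and $Q=(\bar g_{ji})_{i,j\leq2}$. Cramer's rule and the identities $g\bar g=\bar gg=I$ give
\begin{equation}\label{eq_PQ}
\det P=\mu,\qquad \det Q=\mu',\qquad \pair{P}{Q}=2-\sum_{i\leq2}g_{i3}\bar g_{3i}=1+\mu\mu',
\end{equation}
where $\pair{P}{Q}=\sum P_{ij}Q_{ij}$.

By \eqref{eq_eigen} and \eqref{eq_laplace}, we have
$$
\Delta_pA=2A,\qquad \Delta_pA'=2\mu,\qquad \Delta_qA=2\mu',\qquad \Delta_qA'=2A'.
$$
By \eqref{eq_dual}, the mixed derivatives of $A$ and $A'$ in the directions $e_i,e_j'$ are $\pair{d\nu(e_i)}{e_j'}=-P_{ij}$ and $\pair{d\nu'(e_j')}{e_i}=-Q_{ij}$. So the hypothesis says that
$$
\begin{pmatrix}E&-M\\-M^{\mathsf t}&E'\end{pmatrix}\geq0,\qquad\text{where }\tr E=2U,\quad \tr E'=2U',\quad M=aP+bQ.
$$
In particular $U,U'\geq0$. Let $O$ be a rotation matrix. Evaluating this form on the vectors $(se_i,\ t\sum_jO_{ij}e_j')$ and summing over $i=1,2$, we get $Us^2-\pair{M}{O}st+U't^2\geq0$ for all $s,t$. Hence $\pair{M}{O}^2\leq4UU'$. Maximizing over $O$ yields
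$$
4UU'\geq(M_{11}+M_{22})^2+(M_{12}-M_{21})^2=|M|^2+2\det M.
$$
Put $M_-=aP-bQ$. Every $2\times2$ matrix satisfies $|M_-|^2-2\det M_-\geq0$. Subtracting this quantity and using \eqref{eq_PQ}, we obtain
\begin{align*}
4UU'&\geq|M|^2-|M_-|^2+2(\det M+\det M_-)\\
&=4ab\pair{P}{Q}+4a^2\det P+4b^2\det Q=4(a\mu+b)(a+b\mu').\qedhere
\end{align*}
\end{proof}

The case $G=0$ of the next statement is Proposition \ref{propD}.

\begin{proposition}\label{prop_twopoint}
If $\Phi=(3+A)(3+A')$ has a local minimum at a point where both factors are positive, then $\Phi\geq16$ there.
\end{proposition}
\begin{proof}
Let $a=3+A'$ and $b=3+A$ be the values at that point. There $a\,dA+b\,dA'=0$, so
$$
0\leq\Hess\Phi=a\Hess A+b\Hess A'-\frac{2a}{b}\,dA\otimes dA,
$$
and Lemma \ref{lem_twopoint} applies. Suppose that $ab<16$. By the arithmetic-geometric mean inequality,
$$
ab<4\sqrt{ab}\leq a+a+a+\frac{b^2}{a}.
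$$
Thus $aA=ab-3a<b^2/a$, and by symmetry $bA'<a^2/b$. It follows that
$$
0\leq U<\frac ba(a\mu+b),\qquad 0\leq U'<\frac ab(a+b\mu').
$$
Multiplying these inequalities contradicts the lemma.
\end{proof}

\subsection{Uniqueness}
\begin{theorem}\label{thm_unique}
Let $\Sigma=\pa K$ and $\Sigma'=\pa K'$ be complete surfaces with $H=1$ that generate the same domain $D$. If $\Sigma$ is affine complete, then $\Sigma=\Sigma'$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop_domain}, $D=D_\Sigma=D_{\Sigma'}$. So $K$ and $K'$ have the same recession cone $R$, and both $\ell_p(X'(q))$ and $\ell_q'(X(p))$ are nonnegative. Fix $Y_0\in D$ and take $G(p)=\eps\,\ell_p(Y_0)>0$, where $\eps>0$. This is allowed by \eqref{eq_eigen}.

The sublevel sets of $A$ are compact. Indeed, on such a set, $p$ stays in a compact set by Corollary \ref{cor_position} (2). Then $X'(q)\in\overline D$ is bounded by part (1) of that corollary, and $\Sigma'$ is properly embedded.

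\emph{Step 1: a global inequality.} Since $\Phi\geq3(3+A)$, the function $\Phi$ attains its minimum. So $\Phi\geq16$ everywhere, by Proposition \ref{prop_twopoint}. Letting $\eps\to0$, we get
$$
(4+\alpha)(4+\alpha')\geq16,\qquad\text{where }\alpha=\pair{\nu}{X'-X},\quad \alpha'=\pair{\nu'}{X-X'}.
$$
If the tangent planes at $p$ and $q$ are parallel, then $\nu'=\mu\nu$, $\mu\mu'=1$ and $\alpha'=-\mu\alpha$. At such a pair, the inequality becomes
\begin{equation}\label{eq_parallel}
\alpha\,\big(4-\mu(4+\alpha)\big)\geq0.
\end{equation}

\emph{Step 2: $K'\subset K$.} Otherwise $\alpha<0$ somewhere, so for small $\eps$ the minimum of $A=1+\alpha+G$ is less than $1$. At a minimum point, we have $-1\leq\alpha<0$. The derivative in $q$ vanishes there, so the tangent planes are parallel, and \eqref{eq_parallel} gives $\mu>1$. But Lemma \ref{lem_twopoint} with $(a,b)=(1,0)$ gives $A\mu'\geq\mu$, that is, $\mu^2\leq A<1$. This is a contradiction.

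\emph{Step 3: $K\subset K'$.} Take $Y$ in the interior of $K'$, and put $K_s=Y+s(K-Y)$ for $0<s<1$. These sets increase with $s$, and each stays at positive distance from $\pa D$. Since $\Sigma'$ is asymptotic to $\pa D$, the sets $\Sigma'\cap K_s$ are compact. The intersection of all the $K_s$ is $Y+R$, which misses $\Sigma'$. Hence some $K_{s_0}$ lies in the interior of $K'$.

This remains true, with the same $s_0$, if we replace $Y$ by $Y+tV$ with $V\in R\setminus\{0\}$ and $t>0$. The function $m(p)=\pair{\nu(p)}{Y-X(p)}$ tends to $+\infty$ at infinity, and this replacement increases it by $t\pair{\nu}{V}>0$. So we may assume that $m>4/\sqrt{s_0}$ on $\Sigma$.

Suppose that $K\not\subset K'$. Then there is a smallest $s\in(s_0,1)$ such that $K_s$ meets $\Sigma'$. The set $K_s$ lies in $K'$ and touches $\Sigma'$ at a point $X'(q)=Y+s(X(p)-Y)$. The inner normals at $p$ and $q$ agree, and the Gaussian curvatures satisfy $\kappa'(q)\leq s^{-2}\kappa(p)$. By \eqref{eq_laplace}, we get $\mu=(\kappa/\kappa')^{1/4}\geq\sqrt s$. Moreover $\alpha=(1-s)m(p)>0$. Now \eqref{eq_parallel} gives $\sqrt s\,\big(4+(1-s)m(p)\big)\leq4$, or
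$$
m(p)\leq\frac{4}{\sqrt s\,(1+\sqrt s)}<\frac4{\sqrt{s_0}}.
$$
This contradiction completes the proof.
\end{proof}

\section{Proof of main results}\label{sec_proofs}
As before, we normalize $H=1$ by a homothety.

\subsection{Proofs of Theorem \ref{thmA}, Corollary \ref{corB} and Theorem \ref{thmC} (1)}
Proposition \ref{prop_domain} gives Theorem \ref{thmA} (1) and the ``only if'' part of Theorem \ref{thmC} (1).

Conversely, let $D\subset\A^{n+1}$ be a proper regular domain, with $2\leq n\leq9$. By Lemma \ref{lem_approx} and Proposition \ref{prop_smooth}, it is a limit of domains generated by affine complete hypersurfaces with $H=1$. By Proposition \ref{prop_limit}, it is itself generated by such a hypersurface $\Sigma$, and $\Sigma\subset D$ by Corollary \ref{cor_position}. This proves Theorem \ref{thmC} (1).

If $n=2$, Theorem \ref{thm_unique} shows that $\Sigma$ is the only complete surface with $H=1$ generating $D$. Continuous dependence follows from Proposition \ref{prop_limit} and uniqueness. This proves Theorem \ref{thmA}.

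The bijection of Theorem \ref{thmA} preserves recession cones and commutes with volume-preserving affine maps. So the surfaces in Corollary \ref{corB} correspond to the $\Gamma_\tau$-invariant $C$-regular domains with recession cone $\overline C$. By \cite[Theorems A and F]{NS23}, invariant $C$-regular domains exist exactly when $\tau$ is admissible, and are then parametrized by $\R_{\geq0}^m$. They are all defined by real-valued boundary functions, so they all have recession cone $\overline C$. This proves Corollary \ref{corB}.\qed

\subsection{Proof of Theorem \ref{thmC} (2)}
In the absence of uniqueness, we obtain invariance by a degree argument along the path of cocycles $t\tau$, $0\leq t\leq1$.

We use the correspondence of \cite[\S2]{NS23}, which holds in every dimension. Let $\Omega$ be a bounded section of the dual cone, so that $\Omega/\Gamma$ is a closed manifold and $\Gamma_{t\tau}$ acts on $\Omega\times\R$. Let $w_\Omega\in C^0(\overline\Omega)\cap C^\infty(\Omega)$ be the unique convex solution of $\det\D^2w_\Omega=(-w_\Omega)^{-n-2}$ vanishing on $\pa\Omega$ \cite{CY}. Its graph is $\Gamma$-invariant.

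As in \cite[\S5.1]{NS23}, a partition of unity gives a function $u_0\in C^\infty(\Omega)$ with $\Gamma_\tau$-invariant graph. For large $M$, the function $u_0+Mw_\Omega$ is convex and $u_0-Mw_\Omega$ is concave. Since $w_\Omega$ vanishes on $\pa\Omega$, it follows that $u_0$ extends continuously to $\overline\Omega$. Call its boundary value $\varphi$.

The functions with $\Gamma_{t\tau}$-invariant graph are those of the form
$$
u=tu_0+\psi\,w_\Omega,
$$
with $\psi$ a function on $\Omega/\Gamma$. Fix a large $k$, and let $\mathcal U\subset[0,1]\times W^{k+4,2}(\Omega/\Gamma)$ be the open set of pairs $(t,\psi)$ for which $\D^2u>0$. The affine mean curvature of $\Sigma_u$ defines a smooth map $\mathcal H:\mathcal U\to W^{k,2}(\Omega/\Gamma)$. Its derivative in $\psi$ is a scalar operator whose principal symbol is a nonzero multiple of that of $\Delta^2$, so it is Fredholm of index $0$. Let $\mathcal Z=\mathcal H^{-1}(1)$.

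For $(t,\psi)\in\mathcal Z$, the hypersurface $\Sigma_u$ is smooth by elliptic regularity and affine complete by cocompactness. By \S\ref{subsec_support}, it generates the $C$-regular domain $D(\Omega,t\varphi)$, and it lies in this domain by Corollary \ref{cor_position}. So it suffices to show that $\mathcal Z$ meets $\{t=1\}$.

\emph{Step 1: $\mathcal Z$ is compact.} The domains $D(\Omega,t\varphi)$ depend continuously on $t$. By Proposition \ref{prop_limit}, any sequence in $\mathcal Z$ has a subsequence whose hypersurfaces converge smoothly to a complete one with recession cone $\overline C$. The limit is $\Sigma_u$ for a function $u$ with $\D^2u>0$ on all of $\Omega$. By the inverse function theorem applied to the Gauss maps, the support functions converge to $u$ smoothly on compact subsets of $\Omega$. Hence the subsequence converges in $\mathcal U$.

\emph{Step 2: there is exactly one solution at $t=0$, and it is nondegenerate.} For a solution at $t=0$, the function $p\mapsto\ell_p(0)=v/w$ descends to the closed manifold $\Omega/\Gamma$. It vanishes, by \eqref{eq_eigen}. So $v=0$, and \eqref{eq_system} gives $u=w_\Omega$. Conversely, $u=w_\Omega$ is a solution.

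At this solution, we have $L(\phi w)=(\Delta-n)\phi$ for every function $\phi$. Indeed, both operators have the same principal part and annihilate the components of $\nu$. For the variation $\dot u=-\phi w$, we get
$$
\dot w=-\frac{w}{n+2}L\dot u=\frac{w}{n+2}(\Delta-n)\phi.
$$
Since $n(H-1)=-Lv$ and $v=0$, it follows that
$$
n\dot H=-L(\dot u+\dot w)=-\frac1{n+2}(\Delta-n)(\Delta-2n-2)\phi.
$$
This operator is invertible on a closed manifold.

\emph{Step 3: conclusion.} Fredholm maps are locally proper, so $\mathcal H$ is proper on a closed neighborhood $\mathcal N\subset\mathcal U$ of the compact set $\mathcal Z$. Suppose that $\mathcal Z$ misses $\{t=1\}$. For $g$ close to $1$, the set $\mathcal N\cap\mathcal H^{-1}(g)$ then misses both $\{t=1\}$ and the frontier of $\mathcal N$. By Step 2 and the inverse function theorem, it meets $\{t=0\}$ transversely in exactly one point. By the Sard--Smale theorem \cite{Smale}, we can choose $g$ to be a regular value. We obtain a compact $1$-manifold with exactly one boundary point, which is impossible.\qed

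\end{document}
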